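# Bi-Lipschitz stability of Alexandrov spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the bi-Lipschitz form of Perelman's stability theorem. The bi-Lipschitz constant depends only on the dimension and on the bounds for curvature, diameter and volume. There is a relative version for extremal subsets and an equivariant version for finite groups. We also show that every Alexandrov space is locally bi-Lipschitz homeomorphic to its tangent cones.

## 1. Introduction

Let $\mathcal A(n,D,v)$ be the class of compact $n$-dimensional Alexandrov spaces with curvature $\ge-1$, diameter $\le D$ and volume $\ge v>0$. Boundary is allowed.

Perelman [P1] proved that sufficiently Gromov–Hausdorff close members of this class are homeomorphic. Kapovitch [K] gave a full account and a version for extremal subsets. Harvey's Covering Sequence Theorem [H1] was designed to lift these homeomorphisms from orbit spaces. It led to equivariant stability [H2], later extended by Alattar [A1].

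These results are topological. Perelman announced that the homeomorphisms can be chosen bi-Lipschitz, but no proof has appeared; see the introductions of [K] and [A2]. The best available results are the following.

- Bi-Lipschitz charts and stability are known where all singularities are sufficiently mild [BGP]. See [JL] for recent quantitative estimates.
- For arbitrary singularities, stability is known up to Lipschitz homotopy equivalence, by Mitsuishi–Yamaguchi [MY] and Fujioka–Mitsuishi–Yamaguchi [FMY].
- Alattar [A2] proved a Lipschitz gluing theorem. It assumes that local bi-Lipschitz homeomorphisms are given and that the space satisfies a deformation principle.

We prove the full statement, in a uniform and relative form.

**Theorem A.** *Given $n,N,D,v$, there is $L$ with the following property. For every $\varepsilon>0$ there is $\delta>0$ such that every Gromov–Hausdorff $\delta$-approximation $\theta\colon X\to X'$ between members of $\mathcal A(n,D,v)$ is $\varepsilon$-close to an $L$-bi-Lipschitz homeomorphism.*

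*Suppose also that $E_1,\dots,E_N\subset X$ and $E_1',\dots,E_N'\subset X'$ are extremal subsets, with $\theta(E_\nu)$ within Hausdorff distance $\delta$ of $E'_\nu$. Then the homeomorphism can be chosen to carry each $E_\nu$ onto $E_\nu'$.*

*Moreover, every member of $\mathcal A(n,D,v)$ is $L$-bi-Lipschitz homeomorphic to one of finitely many spaces.*

In particular, a noncollapsed limit of closed Riemannian manifolds with a lower sectional curvature bound and bounded diameter is a Lipschitz manifold. In dimension four the theorem strengthens topological stability even qualitatively for smooth manifolds, since homeomorphic smooth four-manifolds need not be bi-Lipschitz homeomorphic [DS].

**Theorem B.** *Let $X$ be a complete finite-dimensional Alexandrov space.*

1. *Every $p\in X$ has a neighborhood that is pointed bi-Lipschitz homeomorphic to a neighborhood of the vertex of $T_pX$.*
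2. *Let $S_1,\dots,S_k$ be closed sets disjoint from an open set $U$, and let $f=(\operatorname{dist}_{S_1},\dots,\operatorname{dist}_{S_k})$ map $U$ properly to an open subset of $\mathbb R^k$. Suppose that for each $x\in U$ there is $w\neq x$ such that shortest paths from $x$ to any two of $S_1,\dots,S_k,\{w\}$ make angles $>\pi/2$. Then $f|_U$ is a fiber bundle with bi-Lipschitz local trivializations.*

**Theorem C.** *Let a compact Lie group $G$ act effectively, isometrically and equicontinuously on spaces $X_i\in\mathcal A(n,D,v)$, converging in the equivariant Gromov–Hausdorff topology to an action on $X$. Along a subsequence there are equivariant homeomorphisms $X\to X_i$ inducing uniformly bi-Lipschitz maps of orbit spaces. If $G$ is finite, these homeomorphisms are themselves uniformly bi-Lipschitz.*

For $\dim G>0$ we do not claim that the lifts are bi-Lipschitz.

**The method.** As in [P1, P2], we use reverse induction on the number of regular coordinates. We glue by Sullivan's hyperbolic version of the torus trick. The difficulty is that a neighborhood of a singular point consists of infinitely many annuli, and gluing them successively multiplies the Lipschitz constants.

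We overcome this with a bounded, almost monotone function of scale (§6). It divides all scales into boundedly many ranges. Within one range, the spheres at any two scales can be compared directly, however far apart those scales are. The centers of the spheres (§5) need not depend on parameters in a Lipschitz way. We measure this failure by a radius, and treat the region inside that radius separately (§7).

Theorems A and B use standard comparison geometry and gradient flows [BGP, Pe], and the following theorem.

**Sullivan's theorem** [Su]. *For every $l\ge2$ there is a closed hyperbolic $l$-manifold $Q$ such that $Q$ minus a point immerses smoothly in $\mathbb R^l$.*

For $l=1$ we use a circle.

**Conventions.** Fix $n$ and $N$. Every space carries $N$ closed subsets, possibly empty, called *marks*. In an Alexandrov space they are extremal subsets. Subspaces carry the restricted metric and marks, and products with manifolds carry the product marks.

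An *embedding* is an open bi-Lipschitz map that preserves each mark and its complement. An *equivalence* is a surjective embedding. A prefix $L$ indicates the bi-Lipschitz constant. Distances between maps are uniform distances. We write $X/t$ for $X$ with distances divided by $t$.

## 2. Deforming embeddings

For compact $\Sigma$, give the cone $c\Sigma$ the metric
$$|t\xi,t'\xi'|=|t-t'|+\min(t,t')\min(|\xi\xi'|,1),$$
and write $|t\xi|=t$. The vertex is $o$, and $c\varnothing=\{o\}$. The marks are the cones over those of $\Sigma$; an empty mark may give either $\varnothing$ or $\{o\}$. On $\mathbb R^j\times c\Sigma$ put $\|(u,y)\|=\max(|u|_\infty,|y|)$.

Let $\mathcal C_{-1}=\{\varnothing\}$. Let $\mathcal C_d$ consist of the metric spaces locally equivalent to open subsets of spaces $\mathbb R^j\times c\Sigma$, with $\Sigma\in\mathcal C_{d-1}$ compact. A member of some $\mathcal C_d$ is called *conical*.

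The complement of the axis $\mathbb R^j\times\{o\}$ in such a model belongs to $\mathcal C_{d-1}$. By induction, each point of a conical space corresponds to the origin in some model. Conical spaces are locally compact and locally connected.

Consider an operation on embeddings of a fixed open subset into its ambient space. Call it *controlled* if it takes the inclusion to an inclusion and, for every $L$, there are $\eta,L'>0$ such that:

- it is defined on the $L$-embeddings within $\eta$ of the inclusion;
- on this set it is $L'$-Lipschitz and produces $L'$-embeddings.

After slightly shrinking domains, composition, inversion, conjugation by a fixed embedding and finite pasting are controlled. This follows from two facts.

**(i)** An embedding $h$ near the inclusion covers any prescribed compact subset of its domain. Indeed, take open sets $O\Subset U'\Subset\operatorname{dom}h$ with $O$ connected. Then $h(U')\cap O$ is nonempty, open and closed in $O$.

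**(ii)** Let $r\ge0$ be any function. A map that is $L$-bi-Lipschitz on every ball $B(x,r(x))$, and moves each $x$ by at most $r(x)/4$, is $\max(L,2)$-bi-Lipschitz.

We also use the *Alexander isotopy*. If $g$ is an $L$-equivalence of $\mathbb R^j\times c\Sigma$ supported in $\{\|x\|\le\rho\}$, put
$$g^\tau(x)=\tau g(x/\tau)\quad(0<\tau\le1),\qquad g^0=\mathrm{id}.\tag{2.1}$$
These are $L$-equivalences. They are $1$-Lipschitz in $g$ and $CL\rho$-Lipschitz in $\tau$.

**Proposition 2.1.** *Let $Y$ be conical. Let $K\subset U$ and $A\subset A'$, with $K$ compact, $A$ closed and $U,A'$ open. There is a controlled operation assigning to an embedding $h\colon U\to Y$, equal to the identity on $U\cap A'$, self-equivalences $h^\tau$ of $Y$ for $0\le\tau\le1$, such that:*

- *$h^0=\mathrm{id}$, and $h^1=h$ on $K$;*
- *$h^\tau$ is the identity on $A$ and outside a fixed compact subset of $U$;*
- *$h^\tau$ is $L'$-Lipschitz in $\tau$.*

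The ideas are those of Edwards–Kirby [EK], Siebenmann [Si], Sullivan [Su] and Siebenmann–Sullivan [SS]. We include a proof because we need the marks and the uniform estimates.

**Lemma 2.2.** *Let $P=\mathbb R^j\times c\Sigma$ and $0<r<r_1<1$. There is a controlled operation taking an embedding $g\colon\{r<\|x\|<1\}\to P$ to an embedding $\bar g\colon\{\|x\|<1\}\to P$ that equals $g$ where $\|x\|\ge r_1$.*

*Proof.* Choose an increasing affine function $s$ of $\log\|x\|$ with $\{-1\le s\le12\}\subset\{r<\|x\|<r_1\}$. Let $\Delta$ be the dilation adding $1$ to $s$. Let $\theta$ be a radial equivalence equal to the identity for $s\le1$ and to $\Delta$ for $s\ge2$.

The map $g\theta g^{-1}$ on $\{0<s<10\}$ extends inward by the identity. Call the extension $\theta_g$. Then $\theta_g\theta^{-1}\Delta$ is close to $\Delta$. It equals $\Delta$ for $s\le-1$ and $g\Delta g^{-1}$ for $3\le s<10$. Its inverse $S$ is therefore defined for $s\le10$ and satisfies
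$$S=\Delta^{-1}\ \text{ on }\{s\le0\},\qquad Sg=g\Delta^{-1}\ \text{ on }\{5\le s\le9\}.$$

Put $\bar g=g$ for $s>5$, and $\bar g=S^qg\Delta^q$ on $\{5-q<s<7-q\}$ for $q\geq1$. Fix the origin. These formulas agree on overlaps. For $q\ge8$ the formula is a conjugate of $S^8g\Delta^8$ by a dilation. So only finitely many controlled maps occur, up to dilation. Facts (i) and (ii), with $r(x)$ proportional to $\|x\|$, finish the proof. ∎

**Lemma 2.3.** *Let $P$ be as above, let $1/2\le r<r_1<1$, and let $B$ be the open unit ball of $\mathbb R^l$. Consider embeddings $g\colon B\times P\to\mathbb R^l\times P$ equal to the identity where $\|z\|\ge r$, $z\in P$. There is a controlled operation taking $g$ to a self-equivalence $\hat g$ of $\mathbb R^l\times P$, which equals $g$ on a fixed neighborhood of $0\times P$ and is supported in $\frac12\bar B\times\{\|z\|\le r_1\}$.*

*Proof.* The case $l=0$ is immediate. Otherwise take Sullivan's manifold $Q$ and an immersion $\iota\colon Q\setminus\{q\}\to\mathbb R^l$. Let $\pi\colon B\to Q$ be the covering by the Poincaré ball, with $\pi(0)\ne q$. After an affine change and a $C^1$-small local modification of $\iota$, we have $\iota\pi=\mathrm{id}$ near $0$. By dilating $\mathbb R^l$, we may assume that $g$ is defined over as large a ball as needed, and seek support over $\bar B$.

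Take a coordinate cube $\{|v|_\infty<2\}$ about $q$, away from $\pi(0)$. Lift $g$ through $\iota\times\mathrm{id}$ to an embedding near the inclusion on $(Q\setminus\{|v|_\infty\le1/4\})\times P$. Extend it by the identity where $\|z\|>r$. It is now defined on the shell $r<\max(|v|_\infty,\|z\|)<1$. Fill in this shell by Lemma 2.2. The result is a self-equivalence of $Q\times P$, equal to the identity for $\|z\|\ge r_1$.

Let $\tilde g$ be its lift to $B\times P$ near the identity. This is controlled for the hyperbolic metric on $B$, and equals $g$ near $0\times P$. Put
$$\chi(v)=\min(1,2-2|v|),\qquad I(v,z)=(v,\chi(v)z).$$
Define $\hat g=I\tilde gI^{-1}$ over $B$, and $\hat g=\mathrm{id}$ elsewhere.

Consider the product of a hyperbolic unit ball about $v$ with $\{\|z\|\le2\}$. There $I$, viewed as a map into $\mathbb R^l\times P$, multiplies distances by $\chi(v)$ up to a bounded factor. So $\hat g$ is uniformly bi-Lipschitz on balls of radius proportional to $\chi(v)$, and moves points by at most $C\chi(v)\,d(\tilde g,\mathrm{id})$. Now apply (ii). The same estimate gives the Lipschitz dependence on $g$. ∎

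*Proof of Proposition 2.1.* Replacing $h$ by $(h^1)^{-1}h$ makes it the identity on $K$. Call this *straightening* $h$ on $K$. To straighten on $K_1\cup K_2$, first straighten on a neighborhood of $K_1$, keeping a neighborhood of $A$ fixed. Then straighten on $K_2$ relative to $A\cup K_1$, and compose the isotopies. The assertion is therefore local in $Y$.

By induction on $d$, we may assume that $Y=\mathbb R^m\times c\Sigma$ and that the assertion holds off the axis. It suffices to straighten near the intersection of $K$ with the axis. Cover this intersection by finitely many cubes of a fine grid in $\mathbb R^m$. We straighten near their skeleta in order of dimension.

Suppose $h$ is the identity near the $(j-1)$-skeleton. For each $j$-face choose a block, namely the product of a slightly smaller concentric face, a small transverse ball and a small ball in $c\Sigma$. Make the blocks disjoint from each other and from the $(j-1)$-skeleton. After rescaling its factors, a block is
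$$\{(v,u,y): |v|\le1,\ |u|_\infty\le1,\ |y|\le1\},\qquad u\in\mathbb R^j .$$
We can arrange, for some $r_0\in(1/2,1)$, that $h$ is the identity on the part $|u|_\infty\ge r_0$ of the block, and near the part $|u|_\infty\geq r_0$ of the face. Fix $r\in(r_0,1)$.

By the inductive hypothesis, straighten $h$ on
$$\{|v|\le1/2,\ |u|_\infty\le r,\ 1/3\le|y|\le2/3\},$$
with support inside the block, away from the axis, and relative to $\{|u|_\infty\ge r\}$. Over $\{|v|<1/2\}$, redefine the result to be the identity where $|u|_\infty>r$ or $|y|>1/3$. Lemma 2.3 now gives an equivalence supported inside the block and equal to $h$ near $\{v=0,\ y=o\}$ in the block. Its Alexander isotopy straightens $h$ near the face.

A block on which $h$ is the identity produces the constant isotopy, and there are only $m+1$ rounds. So a sufficiently fine grid leaves a neighborhood of $A$ fixed. ∎

## 3. Gluing and patching

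Limits of sequences, and the phrase "almost all $i$", refer to a fixed nonprincipal ultrafilter.

Let $X_i$ be pointed $n$-dimensional Alexandrov spaces of curvature $\ge-1$. Let $Z^i_b\subset X_i$ be subsets, defined for $b$ near $0\in\mathbb R^m$. Let $Y$ be the limit of the sets $Z_0^i$, with the limit marks. A *chart* on an open set $V\subset Y$ consists of maps $\varphi_b^i\colon V\to Z^i_b$, for almost all $i$ and all $b$ in a fixed ball about $0$, such that:

1. they are embeddings with a common bi-Lipschitz constant, and are uniformly Lipschitz in $b$;
2. $\varphi^i_0(y)\to y$ for every $y\in V$;
3. if $b_i\to0$ and points $x_i\in Z^i_{b_i}$ converge to a point of $V$, then $x_i\in\varphi^i_{b_i}(V)$ for almost all $i$.

Condition 3 has a uniform form, obtained by arguing by contradiction. For compact $K\subset V$ there is $\eta>0$ such that, for almost all $i$ and all $|b|<\eta$, the image of $\varphi_b^i$ contains every point of $Z_b^i$ within $\eta$ of $\varphi_0^i(K)$.

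**Lemma 3.1.** *If every point of a compact set $K\subset Y$ has a conical neighborhood with a chart, then some neighborhood of $K$ has a chart. It can be chosen to agree with a given chart, having conical domain, near a given compact subset of that domain.*

*Proof.* It suffices to combine charts $\varphi,\psi$ defined near compact sets $K_1,K_2$, keeping $\varphi$ near $K_1$. For almost all $i$ and small $b$, the map $h_b^i=(\psi_b^i)^{-1}\varphi_b^i$ is defined on a fixed neighborhood of $K_1\cap K_2$. These maps are uniformly bi-Lipschitz and uniformly Lipschitz in $b$, and $h^i_0$ converges to the inclusion.

Apply Proposition 2.1 in the domain of $\psi$. Then $\psi_b^i\circ(h^i_b)^1$ is a chart agreeing with $\varphi$ near $K_1\cap K_2$. Use it near $K_2$, and use $\varphi$ near $K_1$. The resulting maps are uniformly bi-Lipschitz below a fixed scale. For small $b$ and almost all $i$, they nearly preserve all larger distances. This gives condition 1. Conditions 2 and 3 are inherited. ∎

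The sequence of families is *locally trivial at $x_i\in Z_0^i$* if $\lim x_i$ has a conical neighborhood with a chart. It is locally trivial *at $(b_i,x_i)$ at scale $r_i$* if this holds for the families $b\mapsto Z^i_{b_i+r_ib}$ in $(X_i/r_i,x_i)$. Changing $r_i$ by a bounded factor makes no difference.

**Lemma 3.2.** *Let $(V,o)$ be a pointed conical space. Suppose that $G_b^i\colon V\to Z_b^i$, for $|b|<\eta$, are uniformly bi-Lipschitz, are uniformly Lipschitz in $b$, and preserve marks and their complements. Suppose that $|G^i_0(o)x_i|\to0$ and that the images contain $Z_b^i\cap B(x_i,\eta)$. Then the sequence is locally trivial at $x_i$.*

*Proof.* The limit $G$ of the $G_0^i$ is an equivalence from a neighborhood of $o$ onto a small ball about $\lim x_i$ in $Y$. On this ball, $G_b^iG^{-1}$ is a chart. ∎

**Patching over a parameter set.** We shall twice use the following procedure; compare [TV]. Let $\Omega\subset\mathbb R^m$, and let $r>0$ be a $\frac1{100}$-Lipschitz function on $\Omega$. Suppose that each ball $B(\beta,3r(\beta))\cap\Omega$ carries a Lipschitz family of equivalences. Suppose also that two such equivalences with the same parameter can be joined by
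$$H_0\circ(H_0^{-1}H_1)^\tau,\tag{3.1}$$
using either (2.1), or Proposition 2.1 with $K=U=Y$ compact.

By the usual packing argument, $\Omega$ is covered by balls $B_\alpha=B(\beta_\alpha,r(\beta_\alpha))$ whose triples fall into $q=q(m)$ classes of disjoint balls. Let $O_\nu$ be the union of the balls $(2-\nu/q)B_\alpha$ of class at most $\nu$.

Suppose a family $H$ has been constructed on $O_{\nu-1}$. Choose a cutoff function $\tau$ supported there and equal to $1$ on the balls $(2-\nu/q)B_\alpha$ of class less than $\nu$. On each tripled ball of class $\nu$ use (3.1), with $H_0$ its own family and $H_1=H$. Keep $H$ where $\tau=1$. This defines a family on $O_\nu$.

After $q$ steps we have a family on $\Omega$. Each value involves **at most $q(m)$ interpolations, independently of $r$**. The cutoff functions are locally $C(m)/r$-Lipschitz.

## 4. Regular systems

A *distance-type function* on an Alexandrov space $X$ is a function
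$$f(x)=\min_{(a,u)\in S}\,(|xa|+u),$$
where $S\subset X\times\mathbb R$ is compact and nonempty. The points $a$ are its *sources*. Away from them, $f$ is locally the distance from a closed set plus a constant. Let $\Uparrow_xf$ be the set of directions of shortest paths from $x$ to sources attaining the minimum. The first variation formula reads
$$d_xf(\xi)=-\max_{\eta\in\Uparrow_xf}\langle\xi,\eta\rangle .$$

Put $[f,g]_x=\max\{\langle\xi,\eta\rangle:\xi\in\Uparrow_xf,\ \eta\in\Uparrow_xg\}$. Then
$$d_xg(\xi)\ge-[f,g]_x\ \text{ for }\xi\in\Uparrow_xf,\qquad d_xg(\nabla_xf)\le[f,g]_x.\tag{4.1}$$
For the second inequality, take $\eta\in\Uparrow_xg$ and use $d_xg(\nabla f)\le-\langle\eta,\nabla f\rangle\le-d_xf(\eta)$. Recall also that gradient flows of semiconcave functions preserve extremal subsets [Pe, §4].

**Definition.** Let $0<c\le1$. A *$(k,v,c,\delta)$-system* consists of:

- a complete marked $n$-dimensional Alexandrov space $(X,p)$ of curvature $\ge-1$, with $\operatorname{vol}B(p,1)\ge v$;
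- a point $w\notin B(p,2)$;
- maps $f_b=(f_b^1,\dots,f_b^k)$, for $b$ in the unit ball of some $\mathbb R^m$, whose coordinates are distance-type functions with sources outside $B(p,2)$.

We require $f_0(p)=0$ and, on $B(p,1)$,
$$|f^j_b-f^j_{b'}|\le|b-b'|,\qquad[f_b^j,\operatorname{dist}_w]\le-c,\qquad[f_b^j,f_b^l]\le\delta\quad(j\ne l).$$
The *fibers* are the sets $Z_b=\{x\in B(p,1):f_b(x)=0\}$.

The coordinates are $1$-Lipschitz and $2$-concave on $B(p,1)$. Inequalities between vectors are meant coordinatewise.

**Lemma 4.1.** *Suppose $\delta\le c^3/4$. Let $x\in B(p,1/2)$ and $y\in\mathbb R^k$, with $e=|f_b(x)-y|_\infty<c^3/12$. Then there is $x'$ with $f_b(x')=y$ and $|xx'|\le6e/c^3$, lying in every mark that contains $x$.*

*Proof.* Follow the gradient flow of $\operatorname{dist}_w$ for time $e/c$. By (4.1), all coordinates of $f_b-y$ now lie in $[-2e/c,0]$.

Next follow the gradient flow of $\omega=\min_j(f^j_b-y_j)$ until $\omega=0$. A direction toward $w$ shows that $|\nabla\omega|\ge c$, so this takes time at most $2e/c^3$. Meanwhile a positive coordinate does not attain the minimum, so by (4.1) it grows at rate at most $\delta$. At the end, all coordinates lie in $[0,2\delta e/c^3]\subset[0,e/2]$.

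We have halved the error while moving at most $3e/c^3$. Iterate. ∎

**Theorem 4.2.** *For all $k,v,c$ there is $\delta>0$ such that, for any $m$, the fibers of every sequence of $(k,v,c,\delta)$-systems with parameters in $\mathbb R^m$ are locally trivial at the base points.*

For $k>n$ and $\delta\leq c^3/4$ there are no systems, since Lemma 4.1 would give a Lipschitz map raising Hausdorff dimension. In §§5–7 we assume the theorem for $k+1$ and prove it for $k$.

We usually omit the index $i$. *Uniform* constants, including those denoted $C$, depend only on $n,N,k,v,c,m$.

## 5. Adding a coordinate and choosing centers

### An averaged distance function

The use of averaged distances together with a volume estimate goes back to Perelman [P1, P2].

Put $\ell=c/100$. Let $q$ be the point at distance $\ell$ from $p$ on a shortest path to $w$. Then $f_0(q)\ge c\ell$. Put $W=B(q,c\ell/10)$.

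For $z\in W$, $x\in B(p,c\ell/10)$ and $|b|\le c\ell/10$, we have $f_b(z)-f_b(x)\ge0.6\,c\ell$ and $|xz|\le1.2\,\ell$. Semiconcavity gives
$$[f_b^j,\operatorname{dist}_z]_x\le-c/4.\tag{5.1}$$

Let $\Psi(x)$ be the average of $|xz|$ over $z\in W$. On $B(p,c\ell/10)$, both $\Psi$ and these distance functions are $\lambda$-concave, where $\lambda=2/\ell$.

We claim that there is $\gamma=\gamma(n,v,c)\in(0,1/8)$ such that, for $x$ in this ball and any direction $\xi$ at $x$,
$$d_x\Psi(\xi)\le\gamma\quad\Longrightarrow\quad d_x\operatorname{dist}_z(\xi)\le-\gamma\ \text{ for some }z\in W.\tag{5.2}$$
By comparison, the band $\{\eta\in\Sigma_x:|\langle\eta,\xi\rangle|\le8\gamma\}$ has volume at most $C(n)\gamma$. Applying $\log_x$, so does the set of $z\in W$ with $|d_x\operatorname{dist}_z(\xi)|\le8\gamma$, after enlarging $C(n)$. Bishop–Gromov bounds $\operatorname{vol}W$ from below. For small $\gamma$, the average of $|d_x\operatorname{dist}_z(\xi)|$ is therefore at least $4\gamma$. If the signed average is at most $\gamma$, the negative part has average at least $3\gamma/2$. This proves (5.2).

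By Bishop–Gromov, choose $v'>0$ with $\operatorname{vol}B(x,r)\ge v'r^n$ for $x\in B(p,1)$ and $r\le1$. Put
$$\varepsilon=c\gamma^2/100,\qquad c'=\varepsilon/4.$$
Let $\delta\le c'^3/4$ be given by Theorem 4.2 for $(k+1,v',c')$. We show that the same $\delta$ works for $(k,v,c)$. Put
$$\kappa=\frac{\delta}{100},\qquad R=\frac{c\kappa}{1000\lambda},\qquad\Lambda=\frac2{c\kappa},\qquad b_0=\frac{c\varepsilon R}{20}.$$

### Complements

Let $|b|\le b_0$ and $x\in Z_b\cap B(p,3R)$. A point $y\in\bar B(p,11R)$ *complements $x$ at $b$* if $d=|xy|>0$ and
$$f_b(y)\ge-\kappa d,\qquad|zy|-|zx|\ge\varepsilon d/2\ \text{ for some }z\in W.$$

**Lemma 5.1.** *In this situation let $0<r\le\kappa d$. For $|b'-b|\le r/(10\Lambda)$, let $g_{b'}$ be distance-type functions with sources in $\bar B(y,\kappa d)$, which are $2\Lambda$-Lipschitz in $b'$. Then the maps $(f_{b'},g_{b'}-t)/r$ form a $(k+1,v',c',\delta)$-system on $(X/r,x)$. Its parameter is $(b',t)$, recentered at $(b,g_b(x))$ and multiplied by $10\Lambda/r$.*

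*Proof.* Let $x'\in B(x,r)$, and let $\xi$ be the direction of a shortest path from $x'$ to a source $y'$. We have
$$f_{b'}(y')-f_{b'}(x')\ge-5\kappa d,\qquad|zy'|-|zx'|\ge(\varepsilon/2-2\kappa)d.$$
Since $\lambda|x'y'|\le\kappa$, semiconcavity gives $d_{x'}f^j_{b'}(\xi)\ge-\delta$ and $d_{x'}\operatorname{dist}_z(\xi)\ge c'$. Thus $[f^j_{b'},g_{b'}]\le\delta$ and $[g_{b'},\operatorname{dist}_z]\le-c'$. Together with (5.1), these are the required inequalities, with $z$ in place of $w$. ∎

**Lemma 5.2.** *In any sequence of systems, suppose that $y_i$ complements $x_i$ at $b_i$, and that $0<r_i\le C|x_iy_i|$. Then the fibers are locally trivial at $(b_i,x_i)$ at scale $r_i$.*

*Proof.* We may assume $r_i\le\kappa|x_iy_i|$. Apply Lemma 5.1 with $g=\operatorname{dist}_{y_i}$. The inductive hypothesis gives a chart $\varphi_{b,t}$ for the sets $Z_b\cap\{g=t\}$. Since $g$ is Lipschitz, the maps $(t,\xi)\mapsto\varphi_{b,t}(\xi)$ into $Z_b$ are uniformly bi-Lipschitz. They satisfy the hypotheses of Lemma 3.2. ∎

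### Centers

If, for almost all $i$, some $y$ with $|py|\ge R/2$ complements $p$ at $0$, then Lemma 5.2 finishes the proof. **From now on we consider only systems with no such $y$.**

Put $\Phi=\Psi-\varepsilon\operatorname{dist}_p$. Our assumption implies
$$\Phi(y)<\Phi(p)-\varepsilon R/4\quad\text{if }f_0(y)\ge0\text{ and }R/2\le|py|\le11R.\tag{5.3}$$

For $|b|\le b_0$, let $M(b)$ be the maximum of $\Phi$ on $\{f_b\ge0\}\cap\bar B(p,10R)$. Choose a point $s(b)$ attaining it.

Moving a distance $e/c$ toward $w$ increases every coordinate of $f_b$ by at least $e$. So this set is nonempty, and
$$\Phi(x)\le M(b)+2e/c\quad\text{if }x\in B(p,9R),\ f_b(x)\ge-e,\ 0\le e\le cR.\tag{5.4}$$

We claim that $s(b)\in Z_b\cap B(p,R)$. First, (5.4) gives $M(b)\ge\Phi(p)-2|b|/c$. Moving $s(b)$ a distance $|b|/c$ toward $w$ gives a point $y$ with $f_0(y)\ge0$ and $\Phi(y)\ge\Phi(p)-\varepsilon R/5$. By (5.3), $|py|<R/2$, and so $|ps(b)|<R$.

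Next suppose that $f_b^l(s(b))>0$ for some $l$. Move a small distance $t$ in a direction of $\Uparrow f_b^l$. By (5.1), $\Phi$ increases by at least $(c/4-\varepsilon)t-o(t)$, while $f_b\ge-\delta t-o(t)$. This contradicts (5.4), and the claim follows.

Applying (5.4) to the points $s(b)$ also shows that $M$ is $2/c$-Lipschitz.

**Lemma 5.3.** *Let $x\in Z_b\cap B(p,3R)$ and $y=s(b')$. If $d=|xy|>0$ and $d\ge\Lambda|b-b'|$, then $y$ complements $x$ at $b$.*

*Proof.* We have $f_b(y)\ge-\kappa d$ and $\Phi(y)\ge M(b)-\kappa d$. Let $y'$ be the point at distance $\gamma d/4$ from $y$ on a shortest path to $x$. Let $\xi$ be the direction of this path at $y'$.

By semiconcavity, $f_b(y')\ge-2\varepsilon d$. So (5.4) gives $\Psi(y')-\Psi(y)\le6\varepsilon d/c$. Semiconcavity of $\Psi$ then gives
$$d_{y'}\Psi(\xi)\le\frac{24\varepsilon}{c\gamma}+\lambda d\le\gamma.$$
Take $z$ from (5.2). Then
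$$|zx|\le|zy|+\frac{\gamma d}4-\gamma\Big(1-\frac\gamma4\Big)d+\frac{\lambda d^2}2\le|zy|-\frac{\gamma d}4 .\qquad∎$$

We measure the failure of $s$ to be Lipschitz by
$$a(b)=\sup_{|b'|,|b''|\le b_0}\big(|s(b')s(b'')|-\Lambda|b-b'|-\Lambda|b-b''|\big).$$
It has the following properties.

**(R1)** The function $a\ge0$ is $2\Lambda$-Lipschitz, and $|s(b)s(b')|\le a(b)+\Lambda|b-b'|$.

Suppose $a(b)>0$, and choose $b',b''$ giving at least half the supremum. For any $x$, the triangle inequality shows that one of them, say $b'$, satisfies $|xs(b')|-\Lambda|b-b'|\ge a(b)/4$. We can also apply Lemma 5.3 with $b'=b$. Together these observations give:

**Corollary 5.4.** *Every $x\in Z_b\cap B(p,3R)$ is complemented at $b$ by a point at distance at least $\max(|xs(b)|,a(b)/4)$, provided this number is positive.*

By Lemma 5.2, it remains only to treat sequences with
$$|p_is_i(0)|\to0,\qquad a_i(0)\to0.\tag{5.5}$$

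Define a radial function by
$$g_b(x)=\inf_{|b'|\le b_0}\big(|xs(b')|+2\Lambda|b-b'|\big).$$
By (R1), the terms with $\Lambda|b-b'|>a(b)$ can be discarded. Taking the closure of the remaining data, we obtain:

**(R2)** The function $g_b$ is of distance type, with sources in $\bar B(s(b),2a(b))$. It is $2\Lambda$-Lipschitz in $b$, and
$$\operatorname{dist}_{s(b)}-a(b)\le g_b\le\operatorname{dist}_{s(b)}.$$

## 6. Trivializing the spheres at all scales

In this section $(f,s)$ is either one of our systems with its centers, or the constant family obtained from one by freezing its parameter. Lemmas 4.1, 5.1 and 5.3 apply in both cases. *Radial data* are such a pair together with any $a,g$ satisfying (R1) and (R2). For $\beta=(b,t)$ put
$$F_\beta=Z_b\cap\{g_b=t\}.$$

**Proposition 6.1.** *For every sufficiently small $\sigma>0$ there are $b_1,L>0$ and a finite list of compact conical spaces, all independent of the radial data, with the following property. Suppose $a(0)\le b_1$, and put*
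$$\Omega=\{(b,t):|b|\le b_1,\ 0<t\le\sigma,\ a(b)\le\sigma t\}.$$
*Then there are a space $\Sigma$ in the list and $L$-equivalences $T_\beta\colon\Sigma\to F_\beta/t$, for $\beta\in\Omega$. As maps into $X$, they are $L$-Lipschitz in $\beta$.*

We always take $b_1$ so small that $a(b)\le\sigma^2/100$ for $|b|\le b_1$. In particular, $\Omega$ is connected.

The proof needs an elementary monotone invariant. Let $\mathcal P$ be a class of compact metric spaces $P$, each with a map $\phi\colon P\to\mathbb R^q$ having $1$-Lipschitz coordinates. Assume that the spaces are uniformly totally bounded, and that their diameters and the maps are uniformly bounded. Call $J\colon P\to P'$ *$\eta$-expanding* if
$$|Jx\,Jy|\ge|xy|-\eta,\qquad\phi'(Jx)\ge\phi(x)-\eta .$$

**Lemma 6.2.** *There is $\mu\colon\mathcal P\to[0,1]$ such that the existence of an $\eta$-expanding map $J\colon P\to P'$ implies $\mu(P')\ge\mu(P)-\eta$. If also $\mu(P')\le\mu(P)+\eta$, then $J$ changes distances and $\phi$ by $o(1)$ and has $o(1)$-dense image, uniformly as $\eta\to0$.*

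*Proof.* Enumerate all pairs of finite rational arrays $(\alpha_{jl})_{j<l\le r}$ and $(\zeta_{jl})_{j\le r,\,l\le q}$. For the $\nu$-th pair put
$$\mu_\nu(P)=\max_{x_1,\dots,x_r\in P}\ \min\big\{|x_jx_l|-\alpha_{jl},\ \phi_l(x_j)-\zeta_{jl}\big\},$$
the minimum being over all entries of both arrays. Set $\mu=\sum_{\nu\geq1}2^{-\nu}\chi(\mu_\nu)$, where $\chi\colon\mathbb R\to(0,1)$ is strictly increasing and $1$-Lipschitz. The first assertion is immediate. It also shows that $\mu$ is continuous under limits.

For the second assertion, take a sequence $J_i\colon P_i\to P_i'$ with $\eta_i\to0$. The limits satisfy $\mu(P)=\mu(P')$. Let $\mathcal R\subset P\times P'$ be the limit of the graphs. Any map $J\colon P\to P'$ with graph in $\mathcal R$ is $0$-expanding. So $\mu_\nu(P')\ge\mu_\nu(P)$ for every $\nu$, and equality must hold throughout.

Every finite subset of $P'$ therefore admits $\eta$-expanding maps to $P$, for all $\eta>0$. By Tychonoff's theorem there is a $0$-expanding map $J'\colon P'\to P$.

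A noncontracting self-map of a compact metric space is a surjective isometry, and all its points are recurrent. Apply this to $J'J$ and $JJ'$. It follows that $J$ is a surjective isometry. Since $\phi$ is nondecreasing along the recurrent orbits, $J$ preserves $\phi$.

Changing one value of a bijection destroys bijectivity. So $\mathcal R$ is exactly the graph of $J$, which proves the assertion. ∎

### Proof of Proposition 6.1

**Step 1: trivializations at a single scale.** Let
$$\Omega_0=\{(b,t):|b|\le b_0/2,\ 0<t\le b_0,\ a(b)\le\kappa t/10\}.$$
For $\beta\in\Omega_0$ and $x\in F_\beta$, we have $t\le|xs(b)|\le2t$, and $s(b)$ complements $x$. The sources of $g_{b'}$ lie within $3a(b)+5\Lambda|b-b'|$ of $s(b)$. So by Lemma 5.1, at scale $\kappa t$ the sets $F_{\beta'}$ near $x$ are the fibers of a $(k+1,v',c',\delta)$-system. There is slack in these inequalities, so the same holds at points of $F_{\beta'}$ when $|\beta'-\beta|/t$ is small.

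Take any sequence of radial data and points $\beta_i\in\Omega_0$. By induction and Lemma 3.1, the compact limit of $F_{\beta_i}/t_i$ is conical and carries a global chart. If $|\beta_i'-\beta_i|/t_i\to0$, Lemma 4.1 shows that points of $F_{\beta'_i}$ converge to points of this limit. By condition 3, the chart maps are therefore surjective on a fixed parameter ball. This includes the case of an empty limit.

It follows that there are uniform $L_0,\eta_0$ and a finite list of compact conical spaces with the following property. Each $\beta\in\Omega_0$ has a *local trivialization*, consisting of $L_0$-equivalences
$$\varphi_{\beta'}\colon\Sigma\to F_{\beta'}/t\qquad(|\beta'-\beta|\le\eta_0t)$$
that are $L_0$-Lipschitz in $\beta'$ as maps into $X$, with $\Sigma$ in the list.

To see this, note that each individual example has a model, by taking a constant sequence. If no finite list worked, we could choose the $i$-th example to have no trivialization with constants $i,1/i$ by any earlier model. But the limit of this sequence trivializes almost all the examples with fixed constants, and it is equivalent to one of their models. This is a contradiction.

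Enlarging $L_0$, take the members of the list pairwise inequivalent. Since $\Omega\subset\Omega_0$ is connected, a single $\Sigma$ serves throughout $\Omega$.

We record a consequence of Lemma 4.1, applied first to $f_b$ and then to $(f_b,g_b)$. If $\beta\in\Omega$, then
$$\operatorname{dist}(x,F_\beta)\le C\big(|f_b(x)|+\big||xs(b)|-t\big|+a(b)\big),\tag{6.1}$$
provided the right side is sufficiently small compared with $t$. If $x$ lies in a mark $E$, the same holds with $F_\beta\cap E$ in place of $F_\beta$.

In Steps 2–4, constants $C$ do not depend on $\sigma$. The symbol $o(1)$ denotes a quantity tending uniformly to zero with $\sigma$, and $o(t)$ means $o(1)\,t$.

**Step 2: comparing distant scales.** For $(b,t)\in\Omega$ write $s=s(b)$. Let $P_{b,t}$ be the space $\bar B(s,2t)/t$ with the functions
$$\operatorname{dist}_s/t,\qquad f_b/t,\qquad\min(\operatorname{dist}_E/t,1)\ \text{ for each mark }E.$$
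Put $\mu(b,t)=\mu(P_{b,t})$. It is continuous in $t$.

For $t'\le t$, define $J\colon P_{b,t}\to P_{b,t'}$ by sending $x$ to the point at distance $(t'/t)|sx|$ from $s$ on a shortest path to $x$. We claim that $J$ is $C\sigma$-expanding.

The gradient flow of $\operatorname{dist}_s^2/2$ for time $\log(t/t')$ takes $Jx$ to $x$ and preserves the marks. On $\bar B(s,3t')$ it is $(1+Ct^2)t/t'$-Lipschitz [Pe, §3]. This gives the required inequalities for distances and for $\operatorname{dist}_E$. The normalized distance from $s$ is preserved. Finally, $f_b(s)=0$ and semiconcavity give $f_b(Jx)/t'\ge f_b(x)/t-4t$. The claim follows, and hence
$$\mu(b,t')\ge\mu(b,t)-C\sigma\qquad(t'\le t).\tag{6.2}$$

If $\Lambda|b-b'|\le\sigma t$, then $|s(b)s(b')|\le2\sigma t$. Each of the two balls maps into the other by moving points at most $2\sigma t$. Therefore
$$|\mu(b,t)-\mu(b',t)|\le C\sigma\qquad(\Lambda|b-b'|\le\sigma t).\tag{6.3}$$

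**Claim.** *Suppose that $(b,t),(b,t')\in\Omega$, that $t'\le t$, and that $\mu(b,t')\le\mu(b,t)+C\sigma$. Then there is an $L_0^4$-equivalence $H\colon F_{b,t}/t\to F_{b,t'}/t'$ with the following property. If $x\in F_{b,t}$ and $\tilde x,u\in X$ satisfy*
$$|x\tilde x|=o(t),\qquad|su|=t'+o(t'),\qquad|su|+|u\tilde x|-|s\tilde x|=o(t'),\tag{6.4}$$
*then $|H(x)u|=o(t')$.*

No bound on $t/t'$ is assumed here.

To prove the claim, note that by Lemma 6.2 the map $J$ is an $o(1)$-approximation that preserves the listed functions up to $o(1)$. By (6.1), after an $o(1)$ perturbation it restricts to an $o(1)$-approximation $F_{b,t}/t\to F_{b,t'}/t'$. This restriction matches the marks up to Hausdorff distance $o(1)$.

Read it as a self-map of $\Sigma$, using the local trivializations. It is $L_0^2$-bi-Lipschitz up to an additive error $o(1)$, and it has $o(1)$-dense image. By Arzelà–Ascoli and the finiteness of the list, it is $o(1)$-close to an $L_0^2$-equivalence. This gives $H$, with $|H(x)\,Jx|=o(t')$.

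Now assume (6.4). Choose $y$ with $|u\,Jy|=o(t')$. Then $|sy|=t+o(t)$ and
$$|s\,Jy|+|Jy\,\tilde x|-|s\tilde x|=o(t').$$
By the law of cosines, the comparison angle $\tilde\angle(Jy,s,\tilde x)$ is $o(1)$. The point $Jy$ lies on a shortest path from $s$ to $y$, so monotonicity of comparison angles gives $\tilde\angle(y,s,\tilde x)=o(1)$. Hence $|xy|=o(t)$, and so $|Jx\,Jy|=o(t')$. This proves the claim.

**Step 3: boundedly many ranges of scales.** For integers $j\ge0$ define
$$u_j(b)=\min\Big(\sigma,\ \inf\Big\{t'+\frac{2\Lambda}\sigma|b-b'|:\ (b',t')\in\Omega,\ \mu(b',t')<j\sigma\Big\}\Big).$$
These functions are $2\Lambda/\sigma$-Lipschitz and nonincreasing in $j$. We have $u_0=\sigma$, and $u_j\ge a/\sigma$ by (R1). For $j_*=\lfloor1/\sigma\rfloor+1$ we have $u_{j_*}=a/\sigma$.

Let $(b,t)\in\Omega$. If $t<u_{j-1}(b)$, then $\mu(b,t)\ge(j-1)\sigma$ by definition. If $t>u_j(b)$, then $\mu(b,t)\le j\sigma+C\sigma$ by (6.2) and (6.3).

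For $\beta=(b,t)$ put
$$t_j=\max(t,u_j(b)),\qquad\pi_j\beta=(b,t_j)\in\Omega.$$
Thus $\pi_0\beta=(b,\sigma)$ and $\pi_{j_*}\beta=\beta$. Either $t_j=t_{j-1}$, or $u_j(b)\le t_j<t_{j-1}=u_{j-1}(b)$. In both cases, using continuity in $t$,
$$\mu(\pi_j\beta)\le\mu(\pi_{j-1}\beta)+C\sigma.$$
So the claim applies to every pair $\pi_{j-1}\beta,\pi_j\beta$.

**Step 4: Lipschitz dependence on the parameter.** Fix $j$. We patch over $\Omega$ with $r(\beta)=\eta t$. Choose $\eta=\eta(\sigma)$ so small that $\pi_{j-1}$ and $\pi_j$ vary by at most $\sigma t/\Lambda$ on $B(\beta,3\eta t)$.

At the center $\beta$ of such a ball, take the map $H\colon F_{\pi_{j-1}\beta}\to F_{\pi_j\beta}$ from the claim. Extend it over the ball by keeping it constant in the two local trivializations.

These local families nearly agree on overlaps. Indeed, let $\tilde\beta=(\tilde b,\tilde t)$ lie in the ball, and let $\tilde x\in F_{\pi_{j-1}\tilde\beta}$. Let $u$ be the point at distance $\tilde t_j$ from $s(\tilde b)$ on a shortest path to $\tilde x$. Let $x\in F_{\pi_{j-1}\beta}$ correspond to $\tilde x$ under the trivialization. Since $|s(b)s(\tilde b)|\le2\sigma t_j$, condition (6.4) holds for the scales $t_{j-1},t_j$. So the local family sends $\tilde x$ to within $o(t_j)$ of $u$. The point $u$ does not depend on the chosen ball.

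Now apply the patching procedure. Perform each interpolation by Proposition 2.1, in the local trivializations of the ball being added. There are at most $q(m+1)$ interpolations at any parameter. So all bi-Lipschitz constants are bounded independently of $\sigma$, and all discrepancies remain $o(1)$. **Fix $\sigma$ so small that every interpolation is defined.** Constants may depend on $\sigma$ from now on.

We obtain uniformly bi-Lipschitz equivalences $H^j_\beta\colon F_{\pi_{j-1}\beta}/t_{j-1}\to F_{\pi_j\beta}/t_j$. For some uniform $\eta'>0$, they satisfy
$$\frac{|H^j_\beta x\ H^j_{\beta'}x'|}{t_j}\le C\Big(\frac{|xx'|}{t_{j-1}}+\frac{|\beta-\beta'|}t\Big)\qquad\text{if }|\beta-\beta'|\le\eta't.\tag{6.5}$$

Take $b_1\le\eta_0\sigma$, so that one local trivialization $\varphi$ covers all the points $(b,\sigma)$. Put
$$T_\beta=H_\beta^{j_*}\circ\dots\circ H_\beta^1\circ\varphi_{(b,\sigma)}.$$
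The number of factors is fixed, so $T_\beta\colon\Sigma\to F_\beta/t$ is uniformly bi-Lipschitz.

By (6.5), $|T_\beta\xi\ T_{\beta'}\xi|\le C|\beta-\beta'|$ when $|\beta-\beta'|\le\eta't$. Otherwise, writing $\beta'=(b',t')$,
$$|T_\beta\xi\ T_{\beta'}\xi|\le2t+a(b)+\Lambda|b-b'|+2t'\le C|\beta-\beta'|.$$
This proves Proposition 6.1. ∎

## 7. Filling in the core

Return to a sequence satisfying (5.5), with the radial data of §5. Fix $\sigma$ and $b_1$ for which Proposition 6.1 holds both with $m$ parameters and with one parameter. Choose a uniform $b_2\le b_1/2$ such that $\Lambda b_2\le\sigma/4$ and, for almost all $i$, $3a(b)\le b_1$ whenever $|b|\le b_2$. Put
$$\rho(b)=a(b)/\sigma,\qquad D_b=Z_b\cap\{g_b\le\sigma\},\qquad\mathbb D=\{y\in c\Sigma:|y|\le\sigma\}.$$
Note that $\rho\le\sigma/100$. Write $T_b(t\xi)=T_{b,t}(\xi)$.

We use the following observation. Suppose that maps $G_t\colon\Sigma\to X/t$ are uniformly bi-Lipschitz, and are Lipschitz in $t$ as maps into $X$. Suppose also that $t$ is a Lipschitz function of the point $G_t(\xi)$. Then the triangle inequality shows that $t\xi\mapsto G_t(\xi)$ is bi-Lipschitz for the cone metric. In particular this applies to $T_b$, since $g_b(T_by)=|y|$.

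**Lemma 7.1.** *For each $|b|\le b_2$ there is a uniformly bi-Lipschitz equivalence $\mathbb D\to D_b$ that equals $T_b$ where $|y|\ge3\rho(b)$ and $y\neq o$.*

*Proof.* Write $a,\rho,s$ for the values at $b$. If $a=0$, then $g_b=\operatorname{dist}_s$, and we extend $T_b$ by $o\mapsto s$.

Suppose $a>0$. Freeze $f_b$ and $s$, and introduce a parameter $u\in\mathbb R$. Put
$$a'(u)=|u|,\qquad g'_u=\min\big(\operatorname{dist}_s,\ g_b+\max(3a-|u|,0)\big).$$
Then $g'_u=\operatorname{dist}_s$ for $|u|\le2a$, and $g'_u=g_b$ for $|u|\ge3a$. Conditions (R1) and (R2) hold. So Proposition 6.1 gives maps $T'_{u,t}$, defined on some model $\Sigma'$.

For $x\ne s$, the function $t\mapsto t-g'_{\sigma t}(x)$ is negative at $0$ and has slope at least $1$ for $t\ge0$. Its unique positive zero is a $1$-Lipschitz function of $x$. This zero is at most $3\rho$ exactly when $g_b(x)\le3\rho$, and it equals $g_b(x)$ otherwise. Define
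$$G_t=\begin{cases}T'_{\sigma t,t}\circ(T'_{3a,3\rho})^{-1}\circ T_{b,3\rho},&0<t\le3\rho,\\ T_{b,t},&3\rho\le t\le\sigma.\end{cases}$$
By the observation, these maps together with $o\mapsto s$ give a uniformly bi-Lipschitz homeomorphism $\mathbb D\to D_b$. It preserves the marks away from $o$.

It remains to mark $o$ independently of $b$. If a mark $E$ is nonempty on $\Sigma$, then $s(b)\in E$ because $E$ is closed. Otherwise $E\cap D_b\subset\{s(b)\}$ for every $b$. In this case Lemma 4.1 shows that $s(b)\in E$ implies $s(b')\in E$ for all $b'$ within a fixed distance of $b$. So it holds for every $b$ or for none. Mark $o$ accordingly. ∎

**Lemma 7.2.** *There are uniform $L,\eta>0$ with the following property. Let $|b_*|\le b_2$ and $\rho_*=\rho(b_*)>0$. Then there are $L$-equivalences $\mathbb D\to D_b$, for $|b-b_*|\le\eta\rho_*$, that are $L$-Lipschitz in $b$ and equal $T_b$ where $|y|\ge5\rho_*$.*

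*Proof.* Suppose not, and take a sequence of counterexamples with $L\to\infty$ and $\eta\to0$. We may assume that the marked cone is fixed. Rescale the spaces and parameters by $1/\rho_*$, and let $Y$ be the limit of $(Z_{b_*},s(b_*))$. The limit of the maps of Lemma 7.1 identifies $\{g<8\}\subset Y$ with $\{|y|<8\}\subset c\Sigma$.

By Corollary 5.4 and Lemma 5.2, every point of this set has a neighborhood with a chart. The maps $T_b$ form a chart on $\{4<|y|<7\}$. Lemma 3.1 gives a chart $\varphi$ near $\{|y|\le6\}$ that agrees with $T$ near $\{5\le|y|\le6\}$. Use $\varphi_b$ for $|y|\le6$ and $T_b$ for $|y|\ge5$.

On a small fixed parameter ball, and for almost all terms, $\varphi_b$ sends $\{|y|\le5\}$ into $\{g_b\le5.1\}$. So the combined maps are uniformly bi-Lipschitz. By Lemma 4.1 and condition 3 for charts, their images contain $Z_b\cap\{g_b\le5\}$. The rest of $D_b$ is covered by $T_b$. This contradicts the choice of the sequence. ∎

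**End of the proof of Theorem 4.2.** Patch the families of Lemma 7.2 over $\{|b|\le b_2:\rho(b)>0\}$. Take $r$ to be a small uniform multiple of $\rho$, and interpolate by the Alexander isotopy (2.1). This isotopy requires no closeness assumption.

At a parameter $b$, all the maps involved equal $T_b$ where $|y|\ge10\rho(b)$. Interpolation preserves this property, and it is $C\rho(b)$-Lipschitz in $\tau$. The cutoff functions are locally $C/\rho(b)$-Lipschitz. We therefore get uniformly bi-Lipschitz equivalences $G_b\colon\mathbb D\to D_b$ and a uniform $\eta'>0$ with
$$d(G_b,G_{b'})\le C|b-b'|\qquad\text{if }|b-b'|\le\eta'\bar\rho,\quad\text{where }\bar\rho=\max(\rho(b),\rho(b')).$$
Where $\rho(b)=0$, let $G_b$ be the map of Lemma 7.1.

The same estimate holds when $|b-b'|>\eta'\bar\rho$. For $|y|>10\bar\rho$ it is the estimate for $T$. For $|y|\le10\bar\rho$, the two images lie within $11\bar\rho$ of $s(b)$ and $s(b')$ respectively, and (R1) applies.

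For almost all $i$ the marked cone is the same. By (5.5), $|G_0(o)p|\to0$. Also $D_b\supset Z_b\cap B(p,\sigma/2)$ for almost all $i$. Lemma 3.2, applied to the open cone ball, proves local triviality. This completes the induction. ∎

## 8. Proofs of the main theorems

### Theorem A

Let marked spaces $X_i\in\mathcal A(n,D,v)$ converge to $X$. After a fixed rescaling, any choice of base points makes them a sequence of systems with $k=m=0$. By Theorem 4.2 and Lemma 3.1, $X$ carries a global chart. Its maps are surjective by condition 3. So almost all $X_i$ are equivalent to $X$, with a common constant.

It follows that there are $L_1$ and a finite list of marked spaces such that every marked member of $\mathcal A(n,D,v)$ is $L_1$-equivalent to one of them. Otherwise we could choose $X_i$ not $i$-equivalent to any earlier term, contradicting the previous paragraph. Enlarging $L_1$, take the members of the list pairwise inequivalent.

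We show that $L=L_1^4$ works. Suppose it fails for some $\varepsilon$. Take counterexamples $\theta_i\colon X_i\to X'_i$ with $\delta_i\to0$. The maps $\theta_i$ identify the two marked limits with a single space $X$. Almost all $X_i$ and $X_i'$ are equivalent to $X$, and hence to the same member $S$ of the list.

Choose $L_1$-equivalences $g_i\colon S\to X_i$ and $h_i\colon S\to X_i'$. Their limits $g,h\colon S\to X$ are $L_1$-equivalences. Then $h_ih^{-1}gg_i^{-1}$ is an $L_1^4$-equivalence whose distance from $\theta_i$ tends to zero. This is a contradiction. ∎

### Theorem B

Apply Theorem 4.2 to a constant sequence with $k=0$, after rescaling. It shows that a neighborhood of $p$ is pointed equivalent to a neighborhood of the origin in some $P=\mathbb R^j\times c\Sigma$. Blow up this equivalence. Since $P$ is invariant under dilations, the limit is a pointed bi-Lipschitz homeomorphism $P\to T_pX$. This proves (1).

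For (2), angles between shortest paths are lower semicontinuous. So near each $x$, after rescaling, the maps $f-f(x)-b$ form a system for some $c>0$ and every $\delta>0$. Apply Theorem 4.2 to constant sequences, and glue over the compact fiber by Lemma 3.1. By properness and condition 3, the resulting maps $\varphi_b$ are onto the nearby fibers. Since $f$ is Lipschitz, $(b,y)\mapsto\varphi_b(y)$ is a bi-Lipschitz trivialization. ∎

### Theorem C

We use three published results.

- By [H2, Theorem A and its proof], the limit group is $G$ and the orbit spaces converge without collapse. Along a subsequence there are equivariant homeomorphisms $\Theta_i\colon X\to X_i$ inducing $o(1)$-approximations $\theta_i\colon X/G\to X_i/G$. The orbit-type filtration of $X/G$ is finite and is tame in the sense of [H1].
- The image in an orbit space of the fixed set of a closed subgroup is extremal [PP, §4].
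- Suppose homeomorphisms of $X/G$ preserve orbit types and converge to the identity. By the Covering Sequence Theorem [H1], the pullbacks of $X$ under them are eventually strongly equivalent to $X$. That is, they eventually lift to equivariant homeomorphisms of $X$.

Mark the orbit spaces by the images of the fixed sets of the isotropy groups. The maps $\theta_i$ preserve these marks. Theorem A gives uniformly bi-Lipschitz homeomorphisms $\theta_i'$ that preserve orbit types and are $o(1)$-close to $\theta_i$. For large $i$, the map $\theta_i^{-1}\theta_i'$ lifts to an equivariant homeomorphism of $X$. Composing with $\Theta_i$ gives an equivariant lift of $\theta_i'$.

Suppose now that $G$ is finite. For each $x$, the orbit map preserves the distance $|xy|$ for all $y$ sufficiently near $x$. So the lift and its inverse have pointwise Lipschitz constants bounded by the bi-Lipschitz constant of $\theta_i'$. Both spaces are geodesic, so the same bound holds globally. ∎
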